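\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title[Large indecomposable Banach spaces]
{A short proof, in ZFC, that indecomposable Banach spaces can be arbitrarily large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46B26, 46E15, 47B38, 03E05}

\begin{abstract}
Koszmider, Shelah and \'Swi\k{e}tek deduced from the generalized continuum hypothesis that there are connected compact spaces $K$ for which $C(K)$ has few operators, is indecomposable, and has arbitrarily large density. We give a short proof of their theorem which needs no additional axiom. The space is generated by explicit pointwise sums of functions on a cube. A single substitution lemma controls its structure, and pressing down takes the place of the diamond principle.
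\end{abstract}

\maketitle

\section{Introduction}

An infinite dimensional Banach space is \emph{indecomposable} if it is not the direct sum of two infinite dimensional closed subspaces. The subject of this paper grew out of three questions, due respectively to Lindenstrauss, to Argyros, and to Koszmider, Shelah and \'Swi\k{e}tek (see \cite{KSS}):
\begin{enumerate}
\item[(A)] \emph{Do indecomposable Banach spaces exist?}
\item[(B)] \emph{Can their densities be arbitrarily large?}
\item[(C)] \emph{Can a positive answer to \textup{(B)} be proved in ZFC?}
\end{enumerate}

Gowers and Maurey \cite{GM} settled (A) with a hereditarily indecomposable space. Such spaces have density at most the continuum $\cc$ (see \cite{PY}), so they are of no help with (B). Examples of another kind were found by Koszmider \cite{few} and Plebanek \cite{Ple}. They are spaces $C(K)$ of real continuous functions with the following property.

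\begin{definition}
An operator on $C(K)$ is a \emph{weak multiplication} if it equals $hI+S$ with $h\in C(K)$ and $S$ weakly compact. If there are no other operators, $C(K)$ has \emph{few operators}.
\end{definition}

An indecomposable $C(K)$ of density above $\cc$ was first obtained by forcing \cite{large}. Then (B) was answered in \cite[Theorem 1.3]{KSS} under the generalized continuum hypothesis, and (C) was left open there. We prove that theorem without its hypothesis.

\begin{theorem}\label{main}
For every cardinal $\lambda$ there is a connected compact Hausdorff space $K$ such that $C(K)$ has few operators and is indecomposable, and all infinite dimensional complemented subspaces of $C(K)$, itself included, have density bigger than $\lambda$.
\end{theorem}

\begin{proof}
Let $\mu=2^{\max(\lambda,\cc)}$, so that $\mu^{\cc}=\mu$. Theorem \ref{construction} gives a ladder algebra $C(K)$, of density $\mu^+$, on which all operators are weak multipliers. It has few operators by Proposition \ref{multiplication}, and $K$ is connected by Proposition \ref{connected}. By Lemma \ref{indec} it is indecomposable. So an infinite dimensional complemented subspace has finite codimension, and hence density $\mu^+$.
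\end{proof}

The general plan comes from \cite{KSS}, which builds on \cite{Hay,few,endo}. One adds infinite sums of disjoint functions, damped by coordinates which run along a ladder, and arranges that any sequence of sets is separated in only countably many ways. An unwanted operator would produce a forbidden separation. In \cite{KSS} the sums are suprema over a Gleason space, and $\diamondsuit$ predicts which one should be added at each stage.

We make two changes. First, our sums are pointwise sums on a cube, so we may substitute constants for their variables. One lemma about such substitutions replaces the theory of strong extensions, the preservation of nonseparation and the analysis of butterfly points. No chain condition is needed either. Second, each term of a sum has \emph{two} damping factors, and either of them can switch off the tail of the sum. This leaves room for many sums at the same stage, so nothing has to be predicted. Indexing generators by two parameters is an idea from Shelah's multidimensional black boxes \cite{Sh883}, although no black box is used here.

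Section 2 contains the operator theory. Section 3 defines ladder algebras and proves what holds for all of them. Section 4 chooses the parameters and eliminates the unwanted operators. Apart from textbook facts, we use only Theorem \ref{groth} below, Fodor's pressing down lemma, and the partition of a stationary subset of a regular uncountable $\kappa$ into $\kappa$ stationary sets \cite[Chapter 8]{Jech}.

The following conventions are in force throughout.
\begin{itemize}
\item $\N=\{1,2,\dots\}$, $\mu$ is an infinite cardinal with $\mu^\cc=\mu$, and $\kappa=\mu^+$. An ordinal is the set of smaller ordinals.
\item $Q=\prod_{n\in\N}[0,1]^n$ and $X=Q^\kappa$. A point $y\in Q$ has \emph{real coordinates} $y_{n,l}$, where $l\le n$. The norm of a function on $X$ is the supremum norm.
\item A function on $X$ \emph{depends on} $N\subseteq\kappa$ if its value at $x$ is determined by $x|N$. A \emph{cylinder based on} $N$ is a set $\{x\in X: x|N=z|N\}$, where $z\in X$ and $N$ is countable.
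\item For a family $\F$ of bounded functions on $X$, the algebra $\langle\F\rangle$ consists of all $\Phi(b_1,\dots,b_r)$ with $b_l\in\F$ and $\Phi:\R^r\to\R$ continuous.
\item A sequence $(f_n)$ is \emph{disjoint} if $f_nf_k=0$ for $n\ne k$. We fix a disjoint sequence of continuous surjections $\varphi_k:[0,1]\to[0,1]$ and put $e_k^\xi(x)=\varphi_k((x_\xi)_{1,1})$ for $\xi<\kappa$.
\end{itemize}

\section{Weak multipliers and an extraction principle}

In this section $\F$ is a family of bounded functions on $X$, each depending on a countable set, which contains the real coordinates of every $x_\xi$. Let $A^0=\langle\F\rangle$ and let $A$ be its uniform closure. By the Stone--Weierstrass theorem $A=C(K)$, where $K$ is the closure of the natural copy of the set $X$ in $\R^\F$.

Every member of $A$ depends on a countable set. So any point of a cylinder lies in a smaller cylinder on which countably many given members of $A$ are constant.

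For an operator $S$ on $A$ define the seminorm
\[
\|S\|_d=\sup\{\limsup_n\|Sf_n\| : (f_n)\text{ is a disjoint sequence in the unit ball of }A\}.
\]
If $h\in A$ depends on $\kappa\setminus\{\xi\}$, then $\|he^\xi_k\|=\|h\|$ for all $k$. Therefore
\begin{equation}\label{norm}
\|hI\|_d=\|h\|\qquad\text{for all }h\in A.
\end{equation}

\begin{theorem}[{\cite[Corollary VI.2.17]{DU}}]\label{groth}
An operator $S$ on $C(K)$ is weakly compact if and only if $\|S\|_d=0$. In that case it maps weakly convergent sequences to norm convergent ones.
\end{theorem}

The next definition and the two lemmas after it are adapted from \cite{few}.

\begin{definition}
An operator $T$ on $A$ is a \emph{weak multiplier} if $Tf_n(z_n)\to0$ whenever $(f_n)$ is a bounded disjoint sequence in $A$ and the points $z_n\in X$ satisfy $f_n(z_n)=0$.
\end{definition}

\begin{lemma}\label{indec}
If $A$ has few operators and $K$ is connected, then $A$ is indecomposable.
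\end{lemma}

\begin{proof}
Let $P=hI+S$ be a projection, with $S$ weakly compact. Since $P^2=P$, the operator $(h^2-h)I$ is weakly compact. By \eqref{norm} we get $h^2=h$, so $h=0$ or $h=1$. Thus $P$ or $I-P$ is a weakly compact projection. By Theorem \ref{groth} the unit ball of its range is norm compact, so that range is finite dimensional.
\end{proof}

\begin{lemma}\label{diagonal}
For every weak multiplier $T$ there is a function $\phi:X\to\R$ such that $\|Tf_n-\phi f_n\|\to0$ for all bounded disjoint sequences $(f_n)$ in $A$.
\end{lemma}

\begin{proof}
Let $\nu_x$ be the Radon measure $T^*\delta_x$ on $K$ and put $\phi(x)=\nu_x(\{x\})$. If the conclusion fails, then along a subsequence there are $z_n\in X$ with $|\int_{K\setminus\{z_n\}}f_n\,d\nu_{z_n}|>\varepsilon$ for a fixed $\varepsilon>0$. By regularity there are $v_n\in A$ with $0\le v_n\le1$, $v_n(z_n)=0$ and $|T(f_nv_n)(z_n)|>\varepsilon$. This is impossible for a weak multiplier.
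\end{proof}

Given a disjoint sequence $(f_n)$ in $A$ and $M\subseteq\N$, let $B(M)$ be the set of those $a$ in the unit ball of $A$ which vanish outside $\bigcup_{k\in M}\{f_k\ne0\}$. The following is a form of Rosenthal's lemma, proved by Kupka's method \cite{Kup}.

\begin{lemma}\label{rosenthal}
Let $T$ be an operator on $A$, let $(f_n)$ be disjoint and let $U_n$ be cylinders. There are an infinite $M\subseteq\N$ and cylinders $V_n\subseteq U_n$ such that $|Ta|\le1$ on $V_n$ whenever $n\in M$ and $a\in B(M\setminus\{n\})$.
\end{lemma}

\begin{proof}
To each choice of an infinite $M$ and cylinders $V_n\subseteq U_n$ assign the number
\[
s=\sup\{Ta(x): a\in B(M),\ n\in M,\ x\in V_n\}\in[0,\|T\|].
\]
Fix a choice for which $s$ exceeds the infimum of these numbers by less than $1$, and split $M$ into infinite sets $M_1,M_2,\dots$. We claim that some $M_l$ works.

Otherwise for every $l$ there are $n_l\in M_l$, $a_l\in B(M_l\setminus\{n_l\})$ and a cylinder $V'_{n_l}\subseteq V_{n_l}$ on which $Ta_l>1$. Let $M'=\{n_l:l\in\N\}$. If $a\in B(M')$, then $a$ and $a_l$ have disjoint supports, so $a+a_l\in B(M)$ and $Ta\le s-1$ on $V'_{n_l}$. The number assigned to $M'$ and $(V'_n)$ is thus at most $s-1$, a contradiction.
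\end{proof}

\begin{lemma}\label{normal}
Suppose that $T$ is not a weak multiplier. After multiplying $T$ by a constant, one can find a disjoint sequence $(f_n)$ in the unit ball of $A^0$ and cylinders $U_n$ such that, for every $n$, the following hold on $U_n$:
\begin{enumerate}
\item[(a)] all the $f_k$ vanish, and $Tf_n$ is constant and at least $13$;
\item[(b)] $T(f_nw)\ge-1$ for all $w\in A^0$ with $0\le w\le1$;
\item[(c)] $|Ta|\le1$ for all $a\in B(\N\setminus\{n\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to a subsequence, changing signs and scaling, we have disjoint $f_n\in A$ and points $z_n$ with $\|f_n\|\le1$, $f_n(z_n)=0$ and $Tf_n(z_n)>14$. Join $n$ and $k$ if $f_k(z_n)\ne0$ or $f_n(z_k)\neq0$. For each $n$ at most one $f_k$ is nonzero at $z_n$, so four vertices span at most four edges. By Ramsey's theorem we may therefore assume that $f_k(z_n)=0$ for all $k,n$. Choose cylinders $U_n\ni z_n$ on which all the $f_k$ vanish, and let
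\[
s_n=\sup\{Ta(x): x\in U_n,\ a\in A^0,\ |a|\le|f_n|\}.
\]
If $h\in A^0$ and $\|h-f_n\|\le\delta$, then $a=\operatorname{sgn}(h)(|h|-\delta)^+$ belongs to $A^0$ and satisfies $|a|\le|f_n|$ and $\|a-f_n\|\le2\delta$. Hence $s_n>14$.

Replace $f_n$ by one of the functions $a$ in the definition of $s_n$, and shrink $U_n$, so that $Tf_n$ is constant and bigger than $s_n-1$ on $U_n$. This gives (a). It also gives (b), because $T(f_n(1-w))\le s_n<Tf_n+1$ on $U_n$. Finally apply Lemma \ref{rosenthal} and renumber to obtain (c).
\end{proof}

\section{Ladder algebras, their connectedness and separations}

\subsection{The algebras}

The damping factors are
\[
u_{n,k}(y)=\prod_{l\le n}\bigl(1-\varphi_k(y_{n,l})\bigr)\quad(y\in Q),\qquad u^\xi_{n,k}(x)=u_{n,k}(x_\xi)\quad(x\in X).
\]
Any $n$ of the functions $u_{n,k}$ have a common zero, yet no measure gives substantial mass to all their zero sets. Similar families are familiar from pathological submeasures \cite{HC}.

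\begin{lemma}\label{holes}
\textup{(1)} For fixed $n$ and $\xi$, the functions $u^\xi_{n,k}$ converge weakly to $1$ as $k\to\infty$.

\textup{(2)} For any $p_1,\dots,p_r\in\N^\N$ there is $y\in Q$ such that $u_{n,p_l(n)}(y)=0$ whenever $l\le r\le n$.
\end{lemma}

\begin{proof}
We have $\sum_k|1-u_{n,k}(y)|\le\sum_{l\le n}\sum_k\varphi_k(y_{n,l})\le n$, which gives (1). For (2), choose $y_{n,l}$ with $\varphi_{p_l(n)}(y_{n,l})=1$.
\end{proof}

Let $E$ be the stationary set of ordinals of cofinality $\omega$ strictly between $\mu$ and $\kappa$. For each $\alpha\in E$ fix a \emph{ladder}, that is, a strictly increasing sequence $(t^\alpha_n)_{n\in\N}$ with supremum $\alpha$. Let $\Gamma=\mathcal P(\N)\times\N^\N\times\N^\N$, a set of size $\cc$.

\begin{definition}\label{ladder}
Fix a colouring $c:\mu\times E\to\Gamma$. We define the \emph{basic functions of index} $\alpha$ by recursion on $\alpha<\kappa$, writing $A^0(N)$ for $\langle\F\rangle$ when $\F$ consists of the basic functions with index in $N$.

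The real coordinates of $x_\alpha$ are basic of index $\alpha$. If $\alpha\notin E$, there are no others. If $\alpha\in E$, choose $\beta_\alpha<\alpha$ and a disjoint sequence $f^\alpha=(f^\alpha_n)$ in the unit ball of $A^0(\beta_\alpha)$. The remaining basic functions of index $\alpha$ are the pointwise sums
\[
g_{i,\alpha}=\sum_{n\in M}f^\alpha_n\;u^i_{n,p(n)}\;u^{t^\alpha_n}_{n,q(n)},\qquad\text{where } i<\mu\text{ and }c(i,\alpha)=(M,p,q).
\]
The uniform closure $A=C(K)$ of $A^0=A^0(\kappa)$ is called a \emph{ladder algebra}.
\end{definition}

By induction, a basic function of index $\alpha$ is bounded by $1$ and depends on a countable subset of $\alpha+1$. So Section 2 applies. We have $|A^0(\beta)|\le\mu$ for $\beta<\kappa$, and distinct real coordinates are at distance $1$. Hence $A$ has density $\kappa$. For the rest of this section $A$ is any ladder algebra.

\subsection{Substitutions}

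For $\alpha\in E$ fix a countable $D_\alpha\subseteq\alpha+1$ which contains $\alpha$ and its ladder and on which all the $f^\alpha_n$ depend. Thus $g_{i,\alpha}$ depends on $D_\alpha\cup\{i\}$. For $N\subseteq\kappa$ put
\[
N_0=N,\qquad N_{k+1}=N_k\cup\bigcup\{D_\alpha:\alpha\in E\cap\overline{N_k}\},\qquad N^*=\bigcup_kN_k,
\]
with closures taken in the order topology. (A similar closure appears in \cite[Lemma 4.5]{KSS}.) Note that $N^*=N$ if $N=\mu$ or if $N$ is a successor ordinal.

\begin{lemma}\label{subst}
Let $\mu\subseteq N\subseteq\kappa$ and $h\in A^0$. There is a map $\pi:X\to X$ which does not change the coordinates in $N$ and satisfies $h\circ\pi\in A^0(N^*)$. Moreover, for each $x$ the range of $h$ contains all numbers between $h(x)$ and $h(\pi(x))$.
\end{lemma}

\begin{proof}
Write $h=\Phi(b_1,\dots,b_r)$ with $b_l$ basic. If all their indices are in $N^*$, take the identity. Otherwise we use induction on the largest of these indices outside $N^*$, which we call $\alpha$. Choose $k$ such that those $b_l$ whose indices are in $N^*$ depend on $N_k$.

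If $\alpha\notin E$, let $J=\{\alpha\}$ and take any $y\in Q$. If $\alpha\in E$, then $\alpha\notin\overline{N_k}$, as $\alpha\notin N_{k+1}$. So there is $m\ge r$ such that the interval $J=[t^\alpha_m,\alpha]$ misses $N_k$, lies above $\beta_\alpha$, and contains no index of a $b_l$ other than $\alpha$. In this case take $y$ from Lemma \ref{holes}(2), applied to the sequences $q$ of all the $g_{i,\alpha}$ among the $b_l$.

Let $\sigma(x)$ be the result of replacing $x_\xi$ by $y$ for all $\xi\in J$. This affects only the $b_l$ of index $\alpha$. The real coordinates of $x_\alpha$ become constants. Each $g_{i,\alpha}$ among the $b_l$ becomes the sum of its terms with $n<m$, which belongs to $A^0(\alpha)$. So $h\circ\sigma$ can be written with basic functions whose indices are in $N^*$ or below $\alpha$. The inductive hypothesis gives a map $\pi'$ for $h\circ\sigma$, and we put $\pi=\sigma\circ\pi'$.

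For the last assertion, fix the coordinates of $x$ outside $J$. If $\alpha\in E$, this fixes all the values $f^\alpha_n(x)$, of which at most one is nonzero. So in both cases every $b_l$, and with them $h$, is a continuous function of $x|J$ on the connected space $Q^J$. Hence $h$ takes all values between $h(x)$ and $h(\sigma(x))$. By the inductive hypothesis $h\circ\sigma$ takes all values between $h(\sigma(x))$ and $h(\pi(x))$.
\end{proof}

\subsection{Three consequences}

\begin{proposition}\label{connected}
$K$ is connected.
\end{proposition}

\begin{proof}
Let $h\in A^0$ and apply Lemma \ref{subst} with $N=\mu$. The function $h\circ\pi\in A^0(\mu)$ is continuous in the product topology of $X$, so its range is an interval. By the last assertion of the lemma, the range of $h$ is an interval too. Hence no member of $A^0$ is at distance less than $1/2$ from a nonconstant $\{0,1\}$-valued function, and $A$ contains no such function.
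\end{proof}

Say that a sequence of cylinders $(W_n)$ is \emph{separated along} $M\subseteq\N$ if there is $a\in A$ such that $a\ge1$ on $W_n$ for $n\in M$ and $a\le0$ on $W_n$ for $n\notin M$.

\begin{proposition}\label{countable}
A sequence of cylinders is separated along only countably many sets.
\end{proposition}

\begin{proof}
Let all the $W_n$ be based on subsets of a countable set $R_0$, and put $N=\mu\cup R_0$. A countable set of ordinals has countable closure, and $E$ lies above $\mu$. So $Z=N^*\setminus\mu$ is countable, and so is
\[
R=R_0\cup Z\cup\bigcup\{D_\alpha:\alpha\in Z\cap E\}.
\]
Let $\mathcal B$ be the closed unital algebra generated by the real coordinates of $x_\xi$ for $\xi\in R$ and by the functions $f^\alpha_n$ and $g_{i,\alpha}$ for $\alpha\in Z\cap E$, $n\in\N$, $i\in R\cap\mu$. It is separable.

Suppose that $a$ separates $(W_n)$ along $M$, and take $h\in A^0$ with $\|h-a\|\le1/3$. Lemma \ref{subst} gives $h\circ\pi=\Phi(b_1,\dots,b_r)$ with all indices in $\mu\cup Z$. Take $y$ from Lemma \ref{holes}(2), applied this time to the sequences $p$ of all the $g_{i,\alpha}$ among the $b_l$. Let $\sigma$ replace $x_i$ by $y$ for all $i\in\mu\setminus R$.

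Then every $b_l\circ\sigma$ is in $\mathcal B$. Indeed, a real coordinate either becomes constant or has its index in $R$. A sum $g_{i,\alpha}$ with $i\in R$ is unchanged. A sum $g_{i,\alpha}$ with $i\notin R$ becomes a finite linear combination of the functions $f^\alpha_nu^{t^\alpha_n}_{n,q(n)}$.

So $h_M=h\circ\pi\circ\sigma\in\mathcal B$. Since $\pi\circ\sigma$ maps each $W_n$ into itself, $h_M\ge2/3$ on $W_n$ for $n\in M$ and $h_M\le1/3$ on $W_n$ for $n\notin M$. Distinct sets $M$ thus give members of $\mathcal B$ at distance at least $1/3$, and there can be only countably many of these.
\end{proof}

\begin{proposition}\label{multiplication}
Every weak multiplier $T$ on $A$ is a weak multiplication.
\end{proposition}

\begin{proof}
Take $\phi$ from Lemma \ref{diagonal} and fix $\varepsilon>0$. For each $\xi<\kappa$ there is $k$ with $\|Te^\xi_k-\phi e^\xi_k\|<\varepsilon$. Approximating $Te^\xi_k$, we find $a_\xi\in A^0$ and $s_\xi\in Q$ such that
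\[
|a_\xi(x)-\phi(x)|\le\varepsilon\qquad\text{whenever }x_\xi=s_\xi.
\]
Choose a successor ordinal $\zeta$ between $\mu$ and $\kappa$ such that $a_\xi$ depends on $\zeta$ for all $\xi<\omega_1$. Apply Lemma \ref{subst} to $a_\zeta$ and $N=\zeta+1$, and let $\sigma$ replace $x_\zeta$ by $s_\zeta$. Since $\zeta\notin E$, the function $h_\varepsilon=a_\zeta\circ\pi\circ\sigma$ belongs to $A^0$.

Let $Y$ be the set of those $x$ for which $x_\xi=s_\xi$ for some $\xi<\omega_1$. For such $x$ and $\xi$, the point $x'=\pi(\sigma(x))$ agrees with $x$ below $\zeta$ and has $x'_\zeta=s_\zeta$. So consecutive terms of the list
\[
h_\varepsilon(x)=a_\zeta(x'),\qquad \phi(x'),\qquad a_\xi(x')=a_\xi(x),\qquad \phi(x)
\]
differ by at most $\varepsilon$. Thus $|h_\varepsilon-\phi|\le3\varepsilon$ on $Y$. As $Y$ meets every cylinder, the norm of a member of $A$ can be computed on $Y$. It follows that $\|T-h_\varepsilon I\|_d\le3\varepsilon$.

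By \eqref{norm}, $\|h_\varepsilon-h_{\varepsilon'}\|\le3\varepsilon+3\varepsilon'$. So $h_\varepsilon$ converges to some $h\in A$ as $\varepsilon\to0$, and $\|T-hI\|_d=0$. Now use Theorem \ref{groth}.
\end{proof}

\section{The construction}

We need a colouring of the kind called ``onto'' by Inamdar and Rinot \cite{IR}. Such colourings go back to Sierpi\'nski and Ulam. For our cardinals the counting argument of Engelking and Kar\l owicz \cite{EK} provides one directly.

\begin{lemma}\label{onto}
There is $c:\mu\times E\to\Gamma$ such that for every stationary $S\subseteq E$ there is $i<\mu$ for which all the sets $\{\alpha\in S:c(i,\alpha)=\tau\}$, $\tau\in\Gamma$, are stationary.
\end{lemma}

\begin{proof}
Choose distinct sets $r_\alpha\subseteq\mu$ for $\alpha\in E$. A \emph{box} is a set $\{\alpha\in E:r_\alpha\cap a=b\}$, where $b\subseteq a\subseteq\mu$ and $|a|\le\cc$. Since $\mu^\cc=\mu$, there are at most $\mu$ boxes, and all $\Gamma$-indexed families of pairwise disjoint boxes can be listed as $(H^i_\tau)_{\tau\in\Gamma}$, $i<\mu$. Put $c(i,\alpha)=\tau$ if $\alpha\in H^i_\tau$, and define $c$ arbitrarily elsewhere.

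Let $S$ be stationary. The union of all nonstationary sets of the form $S\cap H$, with $H$ a box, is nonstationary. Pick distinct $\alpha_\tau\in S$, $\tau\in\Gamma$, outside this union. Choose $a\subseteq\mu$ of size at most $\cc$ such that the sets $b_\tau=r_{\alpha_\tau}\cap a$ are distinct. The boxes given by $(a,b_\tau)$ are pairwise disjoint and each meets $S$ in a stationary set. Let $i$ be the number of this family.
\end{proof}

\begin{theorem}\label{construction}
There is a ladder algebra on which every operator is a weak multiplier.
\end{theorem}

\begin{proof}
Use the colouring from Lemma \ref{onto}. There are $\kappa^{\aleph_0}\cdot2^\cc=\kappa$ disjoint sequences $f=(f_n)$ of functions $X\to[-1,1]$ depending on countable sets. Partition $E$ into stationary sets $E_f$ indexed by these sequences. At stage $\alpha\in E_f$ of Definition \ref{ladder}, let $f^\alpha=f$ if $f$ lies in $A^0(\beta)$ for some $\beta<\alpha$, and let $f^\alpha$ be the zero sequence otherwise. Then every disjoint sequence in the unit ball of $A^0$ equals $f^\alpha$ for stationarily many $\alpha$.

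Suppose that some operator $T$ on $A$ is not a weak multiplier. Take $f=(f_n)$ and $(U_n)$ from Lemma \ref{normal}, whose clauses we quote as (a)--(c), and pick $z_n\in U_n$. We will find cylinders which are separated along every subset of $\N$.

\medskip\noindent\emph{Step 1: choosing the factors.}
For $w\in A^0$ with $0\le w\le1$, let $L_n(w)=Tf_n-T(f_nw)$ be the loss caused by the factor $w$. Applying (b) to $v(1-w)$ and to $(1-v)(1-w)$, we see that on $U_n$
\begin{equation}\label{loss}
L_n(v)\le L_n(vw)+1,\qquad L_n(vw)\le L_n(v)+L_n(w)+1.
\end{equation}
By Lemma \ref{holes}(1), for each $\xi<\kappa$ there is $p_\xi\in\N^\N$ such that the functions $w^\xi_n=u^\xi_{n,p_\xi(n)}$ satisfy
\begin{equation}\label{small}
L_n(w^\xi_n)(z_n)\le1\qquad(n\in\N).
\end{equation}
For $\alpha\in E$ write $v^\alpha_n=w^{t^\alpha_n}_n$. As $\cc<\kappa$, there are $q\in\N^\N$ and a stationary $S\subseteq E$ such that $f^\alpha=f$ and $p_{t^\alpha_n}(n)=q(n)$ for all $\alpha\in S$ and $n\in\N$.

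If $\alpha\in S$ and $c(i,\alpha)=(M,p_i,q)$, then $g_{i,\alpha}=\sum_{n\in M}f_nw^i_nv^\alpha_n$. In that case (c) gives
\begin{equation}\label{term}
\bigl|Tg_{i,\alpha}-\chi_M(n)\,T(f_nw^i_nv^\alpha_n)\bigr|\le1\qquad\text{on }U_n.
\end{equation}

\medskip\noindent\emph{Step 2: pressing down.}
Choose $i$ for $S$ by Lemma \ref{onto}. For a closed unbounded set of $\alpha<\kappa$, all the $U_n$ are based on subsets of $\alpha$, and $T(f_nw^i_nw^\xi_n)$ depends on $\alpha$ for all $\xi<\alpha$ and $n\in\N$. Let $S_0$ be the stationary set of those $\alpha\in S$ which have these properties and satisfy $c(i,\alpha)=(\N,p_i,q)$.

Fix $\alpha\in S_0$. The functions $F^\alpha_n=T(f_nw^i_nv^\alpha_n)$ depend on $\alpha$. We claim that there is $h_\alpha\in A^0(\alpha)$ such that
\begin{equation}\label{approx}
|h_\alpha-F^\alpha_n|\le2\quad\text{on }U_n,\text{ for every }n.
\end{equation}
By \eqref{term}, any $a\in A^0$ with $\|a-Tg_{i,\alpha}\|\le1$ satisfies these inequalities. Apply Lemma \ref{subst} to $a$ and $N=\alpha+1$, and let $\sigma$ replace $x_\alpha$ by $0$. The map $\pi\circ\sigma$ does not change the coordinates below $\alpha$, so $a\circ\pi\circ\sigma$ satisfies the inequalities as well.

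Write $a\circ\pi$ in terms of basic functions of indices at most $\alpha$, and obtain $h_\alpha$ by replacing those of index $\alpha$ by $0$. By (a), all the sums of index $\alpha$ vanish on $U_n$. Hence $h_\alpha=a\circ\pi\circ\sigma$ on $U_n$, which proves the claim.

Each $h_\alpha$ belongs to $A^0(\beta)$ for some $\beta<\alpha$, and $|A^0(\beta)|\le\mu$. By Fodor's lemma, $h_\alpha$ is one and the same function $h$ for all $\alpha$ in a stationary set $S_1\subseteq S_0$.

\medskip\noindent\emph{Step 3: too many separations.}
Choose $j$ for $S_1$ by Lemma \ref{onto}. Take cylinders $W_n$ with $z_n\in W_n\subseteq U_n$ on which $h$ and $L_n(w^j_n)$ are constant.

Let $\alpha\in S_1$. By \eqref{loss} and \eqref{small}, the function $L_n(w^i_nv^\alpha_n)=Tf_n-F^\alpha_n$ is at most $3$ at $z_n$. By (a) and \eqref{approx}, its oscillation on $W_n$ is at most $4$. Using \eqref{loss} and \eqref{small} again, we obtain successively, on all of $W_n$,
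\[
L_n(w^i_nv^\alpha_n)\le7,\qquad L_n(v^\alpha_n)\le8,\qquad L_n(w^j_nv^\alpha_n)\le10.
\]
Since $Tf_n\ge13$ there, $T(f_nw^j_nv^\alpha_n)\ge3$ on $W_n$ for all $n\in\N$ and all $\alpha\in S_1$.

Now let $M\subseteq\N$ be arbitrary, and pick $\alpha\in S_1$ with $c(j,\alpha)=(M,p_j,q)$. By \eqref{term}, $Tg_{j,\alpha}\ge2$ on $W_n$ for $n\in M$, and $Tg_{j,\alpha}\le1$ on $W_n$ for $n\notin M$. So $Tg_{j,\alpha}-1$ separates $(W_n)$ along $M$. The cylinders $W_n$ were chosen before $M$, so this contradicts Proposition \ref{countable}.
\end{proof}

\end{document}
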